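\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\length}{\operatorname{length}}
\begin{document}
\title{Special Lagrangian fibrations on Conic Bundles and the Negative Vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The first part of the paper concerns the threefolds $xy=P(z_1,z_2)$ in $\C^2\times(\C^*)^2$, which include the negative vertex $xy=1+z_1+z_2$. We show that every exact, circle-invariant K\"ahler metric of bounded geometry admits a Special Lagrangian (SLag) torus fibration, singular fibers included. For explicit metrics on the negative vertex the discriminant has codimension one and approximates an amoeba, as Joyce and Gross predicted. A local version of the theorem applies to the Ricci-flat metrics of Yang Li.

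The second part proves the estimate behind these results. On the level $\lambda$ of the moment map, Jacobi fields of the invariant SLag tori are bounded below by $|\lambda|^{\varepsilon}$ times their periods, for every $\varepsilon>0$. This keeps distinct fibers apart while they become singular.
\end{abstract}

\section{Introduction}
Goldstein \cite{Go} and Gross \cite{Gr} construct SLag fibrations on $n$-folds with a $T^{n-1}$-action. They fix the value of the moment map and solve the problem on the reduced space, which is a complex curve. Goldstein also deforms fibrations by torus orbits, using McLean's theorem. Here we apply these ideas to threefolds that have only a circle action. We take a K\"ahler form $\omega$, not necessarily Ricci-flat, and a holomorphic volume form $\Omega$. A submanifold of middle dimension is SLag if $\omega$ and $\mathrm{Im}\,\Omega$ vanish on it. A SLag fibration is a continuous surjection whose fibers are supports of SLag integral cycles \cite[Definition 3.1]{J1}.

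The Strominger--Yau--Zaslow picture of a Calabi-Yau threefold has two kinds of vertices. The positive vertex has a $T^2$-action, and is fibered by the above construction. The negative vertex $xy=1+z_1+z_2$ has only an $S^1$-action. Its reduced spaces are complex surfaces without symmetry, and the reduced metric on the zero level is singular. Gross \cite[Section 4]{Gr} raised the question whether such conic bundles have SLag fibrations. Following Joyce \cite{J1}, he expected a discriminant shaped like an amoeba. Existence was conjectured by Abouzaid, Auroux and Katzarkov \cite[Remark 4.6]{AAK}. Li built Ricci-flat metrics on the negative vertex, and described their expected SLag tori without proving existence \cite[Section 4.12]{Li}.

Fibrations that are only Lagrangian were constructed in \cite{CM}, \cite{AAK} and \cite{EM}. The closest result on SLag fibrations is due to Joyce \cite{J2} (see \cite{Be} for higher dimensions). He fibers open subsets of flat $\C^3$ by non-compact invariant SLag graphs, and obtains the singular ones as limits from the non-zero levels of the moment map. We take the same limit. However our fibers are compact, they are not assumed to be graphs, and the metric near the fixed points is arbitrary.

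In the first part we construct the fibration for every exact invariant metric of bounded geometry (see Theorem 1 and Corollary 1). Some hypothesis at infinity is to be expected, since Yuan \cite{Yu} found an exact K\"ahler form on $(\C^*)^2$ with no SLag fibration by compact fibers. We then exhibit metrics on the negative vertex whose discriminant is close to the amoeba (see Theorem 3), and we apply Theorem 1 to Li's metrics. On the non-zero levels we treat SLag surfaces as pseudoholomorphic curves, in the manner of \cite{Gro} and \cite{CJL}. The main difficulty is that different fibers might touch in the limit on the zero level.

In the second part we prove the estimate that excludes this (Theorem 2). A Jacobi field defines an injective solution of a weighted Cauchy-Riemann system, like the univalent maps of \cite{AN}. We study it by the classical length-area method and by the argument principle, which is also central in \cite{J2}.

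\section{Conic bundles with a circle action}
\subsection{The fibration and its singular fibers}
Let $Y=(\C^*)^2$, $\log z_j=\ell_j+i\theta_j$ and $\ell=(\ell_1,\ell_2)$. Let $P$ be a holomorphic function on $Y$ with $0$ as a regular value. Put
\[X=\{xy=P(z)\}\subset\C^2\times Y,\]
and let $\pi:X\to Y$ be the projection. The circle acts by $(e^{it}x,e^{-it}y,z)$, with generator $\xi$. We identify its fixed curve $Z$ with $\{P=0\}\subset Y$. The volume forms are
\[\Omega_Y=-d\log z_1\wedge d\log z_2=\alpha+i\beta,\qquad \Omega=\frac{dx}{ix}\wedge\Omega_Y .\]
Thus $\alpha=d\theta_1\wedge d\theta_2-d\ell_1\wedge d\ell_2$ and $\beta=d(\ell_2d\theta_1-\ell_1d\theta_2)$.

Let $M\subset X$ be an invariant open set with a K\"ahler form $\omega=d\vartheta$, where $\vartheta$ is invariant. Let $g$ be its metric and $\mu=\vartheta(\xi)$ the moment map. We assume that $(\pi,\mu)$ induces a homeomorphism of $M/S^1$ onto $Y_B\times I$. Here $B\subset\R^2$ is open and convex, $Y_B=\ell^{-1}(B)$, and $I$ is an open interval containing $0$. We also assume that $M$ contains the fixed points over $Y_B$. SLag submanifolds are calibrated by $\mathrm{Re}\,\Omega$ for the metric $\tilde g=|\Omega|^{2/3}g$, where $|\Omega|$ is the comass.

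Let $0<\delta<1$. Call a point {\it $\delta$-regular} if the exponential map of $\tilde g$ there embeds the closed $\delta$-ball, and on this ball $|\mathrm{sec}|<\delta^{-2}$ and $|d\ell|<\delta^{-1}$. Call $q\in M$ {\it deep} if for some $\delta$ the box
\[|\ell-\ell(q)|\le C_0\delta^{-3},\qquad |\mu-\mu(q)|\le\delta\]
lies in $B\times I$ and all points over it are $\delta$-regular. The absolute constant $C_0$ is fixed in Section 2.2. The deep points form an invariant open set $M_0$.

\begin{thm}
There is a continuous invariant map $F=(\mu,f):M_0\to\R\times\R^2$ with the following properties.

(i) Each fiber $F^{-1}(\lambda,b)\neq\emptyset$ equals $L_{\lambda,b}\cap M_0$, where $L_{\lambda,b}\subset M$ is the compact connected support of a SLag integral cycle.

(ii) If $L_{\lambda,b}$ misses $Z$, in particular if $\lambda\ne0$, then it is a smooth $3$-torus and $F$ is a smooth submersion near $L_{\lambda,b}\cap M_0$.

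(iii) Every point of $L_{0,b}\cap Z$ is a singular point of $L_{0,b}$.
\end{thm}

We say that $\omega$ has {\it bounded geometry} if $M=X$ and, for each compact $I'\subset I$, all points of $\mu^{-1}(I')$ are $\delta$-regular for a single $\delta$.

\begin{cor}
If $\omega$ has bounded geometry, then $F:X\to I\times\R^2$ is a proper SLag torus fibration. Its discriminant is $F(Z)\subset\{0\}\times\R^2$.
\end{cor}

\subsection{Tori in the reduced spaces}
Let $\varpi$ be a K\"ahler form on an open subset of $Y$, and define $\sigma>0$ by $\alpha^2=\sigma^2\varpi^2$. The forms $\alpha,\beta,\sigma\varpi$ are orthogonal self-dual forms of equal length. Hence the surfaces $\Sigma$ on which $\varpi$ and $\beta$ vanish are the holomorphic curves of an almost complex structure $J$ compatible with $\alpha$. We measure lengths with the metric of $\varpi$. For any vector field $V$ along $\Sigma$, linear algebra gives
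\begin{equation}\label{star}
\alpha|_\Sigma=\sigma\,dA,\qquad i_V\beta|_\Sigma=-\sigma*(i_V\varpi|_\Sigma).
\end{equation}
If $V$ is normal, then $i_V\varpi|_\Sigma$ has length $|V|$ and $i_V\alpha|_\Sigma=0$.

Put $\cL h=\sigma^{-1}\mathrm{div}(\sigma\nabla h)$, and call $h$ {\it harmonic} if $\cL h=0$. A {\it pair} is a map $(h,h^*)$ with $dh^*=\sigma*dh$. On a simply connected domain every harmonic function belongs to a pair. A non-constant pair is locally a holomorphic function composed with an orientation-preserving homeomorphism. The zeros of $dh$ are isolated and of negative index, and they are exactly the points of local degree greater than one \cite{Bers}. In particular $h$ and $h^*$ obey the maximum principle.

A {\it leaf} is an embedded $J$-holomorphic torus $\Sigma$ whose inclusion in $Y$ is a homotopy equivalence. It has $\int_\Sigma\alpha=4\pi^2$, and we define its barycenter by
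\[b(\Sigma)=\frac1{4\pi^2}\int_\Sigma\ell\,\alpha .\]
The form $\ell_2d\theta_1-\ell_1d\theta_2$ is closed on $\Sigma$. Wedging it with $d\theta_j$ shows that it is cohomologous to $b_2d\theta_1-b_1d\theta_2$.

A {\it Jacobi field} is a normal field $V$ with $i_V\varpi|_\Sigma$ and $i_V\beta|_\Sigma$ closed. By McLean's theorem (\cite{Mc}, and \cite[Section 2.2]{J1} for K\"ahler metrics), the leaves form a $2$-manifold whose tangent vectors are the Jacobi fields. They persist smoothly under exact deformations of $\varpi$. On the universal cover $\tilde\Sigma$ a Jacobi field $V\neq0$ defines a pair
\[\Phi=(\phi,\phi^*),\qquad d\phi=i_V\varpi,\quad d\phi^*=-i_V\beta .\]
Up to sign and order, the periods of $\phi^*$ are the components of $2\pi\,db(V)$. Since $\int_\Sigma d\phi\wedge d\phi^*>0$, the periods of $\Phi$ form a lattice. So $db(V)\ne0$, and $b$ is a local coordinate on the space of leaves. Since $\chi(\Sigma)=0$, the form $d\phi$ has no zeros. Thus $\Phi$ descends to a covering of tori, and {\it $\Phi:\tilde\Sigma\to\R^2$ is a diffeomorphism}.

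\begin{lem}
Let $\varpi$ be an exact K\"ahler form on $Y$, uniformly equivalent to the flat form $\varpi_\flat=\sum d\ell_j\wedge d\theta_j$. Then each $b\in\R^2$ is the barycenter of exactly one leaf, and the leaves are the fibers of a smooth submersion $Y\to\R^2$.
\end{lem}
{\bf Proof:} Put $\varpi_t=(1-t)\varpi_\flat+t\varpi$. The map $(t,\Sigma)\mapsto(t,b(\Sigma))$, where $\Sigma$ is a leaf of $\varpi_t$, is a local diffeomorphism to $[0,1]\times\R^2$. We claim that it is proper. On a leaf, $\alpha$ is uniformly comparable with the flat area form. By monotonicity the leaves have bounded diameter, so those with bounded barycenter stay in a compact set. Apply Gromov compactness \cite{Gro}. As $\pi_2(Y)=0$ there are no holomorphic spheres, so there is no bubbling and the domain cannot degenerate. The limit map is an isomorphism on $\pi_1$, hence simple. The first Chern class and the intersection form of $Y$ vanish, so the limit is embedded by the adjunction formula \cite{MS}. This proves the claim.

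Our map is therefore a covering. Distinct leaves of one form are disjoint, by positivity of intersections. So the only leaves of $\varpi_\flat$ are the orbits $\ell^{-1}(b)$, and the covering has one sheet. The total space of the leaves of $\varpi$ maps to $Y$ injectively and properly. It does so by a local diffeomorphism, because Jacobi fields have no zeros. Hence this map is a diffeomorphism. Q.E.D.

We return to $M$. For $\lambda\ne0$, $\pi$ identifies $\mu^{-1}(\lambda)/S^1$ with $Y_B$. Let $\omega_\lambda$ and $g_\lambda$ be the reduced form and metric. Since $\mu$ vanishes on $Z$ and increases along the flow $(e^tx,e^{-t}y)$, we have $x\ne0$ where $\mu>0$ and $y\ne0$ where $\mu<0$. So $\omega_\lambda=d\vartheta_\lambda$, where $\vartheta_\lambda$ is induced by $\vartheta-\lambda\,d\arg x$ for $\lambda>0$ and by $\vartheta+\lambda\,d\arg y$ for $\lambda<0$. On $Y_B-Z$ the forms $\omega_\lambda$ extend smoothly through $\lambda=0$. Since $i_\xi\Omega=\Omega_Y$, a leaf of $\omega_\lambda$ lifts to a SLag $3$-torus of $\tilde g$-volume $8\pi^3$, and $\sigma=|\Omega||\xi|$.

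Given $\lambda\neq0$ and a compact convex $B'\subset B$, the form $\omega_\lambda$ extends from $Y_{B'}$ to a form as in Lemma 1. Indeed $\omega_\lambda=dd^cu$, because $Y_B$ is Stein. Take a smooth convex function $G(\ell)$ on $\R^2$ with Hessian bounded between positive constants, negative on $B'$, and with $\{G\le0\}\subset B$. For large $A$ take a regularized maximum of $u$ and $AG$ near $\{G\le0\}$, and continue it by $AG$. In particular the leaves of $\omega_\lambda$ are determined by their barycenters.

Let $q$ be deep with $\mu(q)=\lambda\ne0$. Let $B'$ be the disc in the definition of deepness, and take the leaf of the extended form through $\pi(q)$. If it left $Y_{B'}$, it would contain at least $C_0\delta^{-3}/4$ points at which $|\ell-\ell(q)|=0,3,6,\ldots$, such that the $\delta$-balls about their lifts are disjoint and lie over $B'$. By monotonicity for minimal submanifolds, each ball contains volume at least $c\delta^3$, with $c$ absolute. We fix $C_0$ so large that the total exceeds $8\pi^3$. Then our leaf is a leaf of $\omega_\lambda$ and lies over the box. We define $f(q)=f_\lambda(\pi(q))$ to be its barycenter. This proves Theorem 1 on $\{\mu\ne0\}$.

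From now on all leaves of $\omega_\lambda$ have lifts in a fixed compact set $Q\subset M$. The positive constants $c,C,s_0$ may depend on $Q$, but not on $\lambda$ or on the leaf. Put
\[\Lambda=2+\big|\log|\lambda|\big| .\]
Let $r$ be an invariant function, positive off $Z$ and equal near $Z$ to the distance from $Z$. Near $Z$ we have $\mu=a_1|x|^2-a_2|y|^2+O(r^3)$ with $a_j>0$, and $\pi^*dP=x\,dy+y\,dx$. So on $Q$
\begin{equation}\label{comp}
\sigma\asymp r,\qquad r^2\asymp|P|+|\mu|,\qquad g_\lambda\asymp g_\flat+r^{-2}|dP|^2 .
\end{equation}
Here $g_\flat$ is the flat metric, and $\asymp$ means that the ratio is bounded above and below. Also $|x|\asymp r$ where $\mu\ge0$, and $|y|\asymp r$ where $\mu\le0$.

Let $d$ be the $g$-distance between orbits, and put $\vol(G)=\int_G\alpha$ for $G\subset\tilde\Sigma$. For $q\in\tilde\Sigma$ let $U(q,s)$ be the component of $\{d(q,\cdot)<s\}$ through $q$. An {\it $s$-patch} is a connected open subset of $\tilde\Sigma$, of $d$-diameter at most $\min(s,s_0)$, on which $r\le s$. For $s_0$ small, the image of a patch in $Y$ lies in a small ball, so the patch embeds in $\Sigma$.

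\begin{lem}
(a) $\vol U(q,s)\ge cs^3$ for $s\le s_0$.

(b) On an $s$-patch, $\int\alpha\le Cs^3$, $\int dA\le Cs^2$ and $\int\sigma^{-1}dA\le C\Lambda s$. Also $\int_\Sigma\sigma^{-1}dA\le C\Lambda$.

(c) If the boundary of a relatively compact domain $G\subset\tilde\Sigma$ lies in an $s$-patch, then $\vol(G)\le Cs^2\length(\partial G)$.

(d) $\cL(\log r+Cr)\ge0$ near $Z$.
\end{lem}
{\bf Proof:} The lift $L$ of $\Sigma$ is minimal for $\tilde g$ and has fixed volume. So (a) and the first bound in (b) follow from monotonicity \cite{Si}. Minimality also gives $\cL h=\mathrm{tr}_{TL}\nabla^2h+O(|dh|)$ for invariant functions $h$ on $M$. The Hessian of $r^2$ is, up to $O(r)$, twice a Hermitian projection of complex rank $2$. Such a projection has trace $2$ on every Lagrangian plane. Hence $\cL r^2=4+O(r)$, and near $Z$
\[\cL r\ge\frac1{2r},\qquad \cL\log r=\frac{2-2|\nabla r|^2}{r^2}+O(r^{-1}).\]
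This gives (d). By (\ref{comp}) the function $w=\log(Cr|\lambda|^{-1/2})$ satisfies $1\le w\le C\Lambda$. Therefore $\cL(w^2/2)\ge r^{-2}-C\Lambda r^{-1}$. Multiply the inequalities for $r$ and for $w^2/2$ by a cut-off function at scale $s$ about a point of $Z$, and integrate by parts once. On the $s$-ball we get first $\int r^{-1}\alpha\le Cs^2$, and then $\int r^{-2}\alpha\le C\Lambda s$. This proves (b) for small $s$. A finite covering gives the rest of (b).

For (c) note that $\alpha$ has a local primitive of length at most $Cs^2$ on the patch. This is clear for $s\ge c$. For small $s$ use coordinates $(\zeta,P)$ centered at a nearby point of $Z$, and integrate $\Omega_Y$ in $\zeta$. The result is $a\,dP$ with $|a|\le Cs$ and $|dP|\le Cs$. The local primitive differs by an exact form from a primitive on the universal cover of $Y$, so Stokes' theorem applies. Q.E.D.

\subsection{Passing through the zero level}
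The following estimate is proved in Section 3.

\begin{thm}
For each $\varepsilon>0$ there is $c=c(Q,\varepsilon)>0$ such that every Jacobi field on a leaf of $\omega_\lambda$, $\lambda\ne0$, with lift in $Q$ satisfies $|V|\ge c|\lambda|^\varepsilon|db(V)|$ at every point. Consequently $|df_\lambda|_{g_\lambda}\le C|\lambda|^{-\varepsilon}$ on compact subsets of $M_0$.
\end{thm}

We combine it with the fact that leaves move by only a fixed power of $|\lambda|$ when the level changes. Let $\Sigma_t$ be leaves of $\varpi+t\,d\kappa$ with normal velocity $V$, and let $\chi$ be a function on $Y$. Then
\begin{equation}\label{speed}
\Big|\frac d{dt}\int_{\Sigma_t}\chi\alpha\Big|=\Big|\int_{\Sigma_t}d\chi(V)\alpha\Big|\le2\pi\sup|d\chi|\,\|V\|,\qquad\|V\|^2=\int_{\Sigma_t}|V|^2\alpha .
\end{equation}
Suppose that the barycenter is constant, and put $\gamma=i_V(\varpi+t\,d\kappa)|_{\Sigma_t}$. Then $\gamma+\kappa$ is closed, and $\sigma*\gamma$ is exact by (\ref{star}). So $\|V\|^2=\int\gamma\wedge\sigma*\gamma=-\int\kappa\wedge\sigma*\gamma$, and
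\begin{equation}\label{kappa}
\|V\|\le2\pi\sup\nolimits_{\Sigma_t}|\kappa| .
\end{equation}

\begin{lem}
Let $\Sigma$ be a leaf of $\omega_\lambda$ with barycenter $b$, and let $|\lambda|$ be small. Measure Hausdorff distance with $g_\flat$.

(a) If $|\lambda|/2\le|\lambda'|\le|\lambda|$, then $\omega_{\lambda'}$ has a leaf with barycenter $b$ within distance $C|\lambda|^{1/12}$ of $\Sigma$. The signs of $\lambda$ and $\lambda'$ may differ.

(b) If $\sqrt\Lambda|\eta|$ is small, then $\omega_\lambda$ has a leaf with barycenter $b+\eta$ within distance $C(\sqrt\Lambda|\eta|)^{1/4}$ of $\Sigma$.
\end{lem}
{\bf Proof:} (a) The metrics $g_\lambda$ and $g_{\lambda'}$ are uniformly equivalent by (\ref{comp}). We claim that $\kappa=\vartheta_{\lambda'}-\vartheta_\lambda$ has length at most $C|\lambda|^{1/3}$.

By invariance, $\vartheta$ kills the normal directions at points of $Z$. So $\vartheta=\pi^*\vartheta_Z+O(r)$ for a smooth form $\vartheta_Z$ on $Y_B$, and $\vartheta_\lambda=\vartheta_Z+O(r+|\lambda|/r)=\vartheta_Z+O(r)$. This proves the claim where $|P|\le|\lambda|^{2/3}$. Elsewhere we join the two levels by the flow of $W=\nabla\mu/|\nabla\mu|^2$, which preserves $\pi$. Along the way $r\ge c|\lambda|^{1/3}$, $|W|\le C/r$ and $|\nabla W|\le C/r^2$. The forms $\vartheta-\mu\,d\arg x$ on $\{\mu\ge0\}$ and $\vartheta+\mu\,d\arg y$ on $\{\mu\le0\}$ are bounded in $C^1$, and they agree where $\mu=0$. Their Lie derivatives along $W$ are $O(|\lambda|^{-2/3})$, and the claim follows.

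Extend $\omega_\lambda$ and $\omega_{\lambda'}$ from a fixed neighbourhood of $\pi(Q)$ as in Section 2.2, and join the extensions linearly. Lemma 1 gives a smooth path of leaves $\Sigma_t$ with barycenter $b$, starting at $\Sigma$. While $\Sigma_t$ stays in that neighbourhood, $\mathrm{Re}\,\Omega$ is at least $c$ times the volume form on its lift to $\mu^{-1}(\lambda)$. Let $v(s)$ be the volume of this lift in the $s$-ball about one of its points. Stokes' theorem and the isoperimetric inequality give $v\le C(v')^{3/2}$, so $v\ge cs^3$. Hence $\int\alpha\ge cs^3$ over the part of $\Sigma_t$ in any small flat $s$-ball centered on $\Sigma_t$.

Suppose that a point of one of $\Sigma$, $\Sigma_t$ is at distance $s$ from the other. Apply (\ref{speed}) and (\ref{kappa}) to a bump function on the $s$-ball about this point. We get $cs^3\le Cs^{-1}|\lambda|^{1/3}$. So $\Sigma_t$ never leaves the neighbourhood, and (a) follows.

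(b) For a Jacobi field, $d\phi^*$ minimizes $\int\sigma^{-1}|\cdot|^2dA$ in its cohomology class. Comparison with a constant combination of the $d\theta_j$ gives $\|V\|\le C\sqrt\Lambda\,|db(V)|$, by Lemma 2(b). Now repeat the argument for the leaves with barycenters $b+t\eta$. Q.E.D.

{\bf Proof of Theorem 1:} We work near a deep point of the zero level. By (\ref{comp}) we have $g_\lambda\le C(g_\flat+|dP|^2/|P|)$. So the $g_\lambda$-distance between nearby points $z,z'$ is at most $C|z-z'|^{1/2}$. For $\lambda,\lambda'$ as in Lemma 3(a), each $z$ lies within $C|\lambda|^{1/12}$ of a point $z'$ with $f_{\lambda'}(z')=f_\lambda(z)$. Theorem 2 with $\varepsilon=1/120$ gives
\[|f_\lambda(z)-f_{\lambda'}(z)|\le C|\lambda|^{1/24-\varepsilon}=C|\lambda|^{1/30}.\]
We sum over dyadic levels. It follows that $f_\lambda$ has a single continuous limit $f_0$ as $\lambda\to0$ from both sides, and that $|f_\lambda-f_0|\le C|\lambda|^{1/30}$. Thus $F$ extends continuously to $M_0$.

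Let $q\in M_0$ and $F(q)=(0,b)$. The leaf of $\omega_\lambda$ through $\pi(q)$ has barycenter $b+O(|\lambda|^{1/30})$. By Lemma 3(b), the leaf $\Sigma_\lambda$ with barycenter exactly $b$ exists for small $\lambda$, and its distance from $\pi(q)$ tends to $0$. Along a sequence $\lambda_k\to0$ the lifts converge to an integral cycle calibrated by $\mathrm{Re}\,\Omega$, by the Federer-Fleming theorem \cite{Si}. By monotonicity they converge to its support $L_{0,b}$ in Hausdorff distance. So $L_{0,b}$ is compact, connected and invariant, and it contains $q$. Since $\Sigma_\lambda$ depends only on $b$, it contains all of $F^{-1}(0,b)$. Conversely $F=(0,b)$ on $L_{0,b}\cap M_0$, by continuity. This proves (i).

If $L_{0,b}$ misses $Z$, the leaves $\Sigma_{\lambda_k}$ stay in a compact subset of $Y_B-Z$. There $\omega_\lambda$ is smooth in $\lambda$ and exact. As in Lemma 1, a subsequence converges to a leaf of $\omega_0$. Its deformations, with $\lambda$ as a parameter, lift to a foliation of a neighbourhood of $L_{0,b}$. They are fibers of $F$ by uniqueness and continuity. This proves (ii). We prove (iii) at the end of Section 3.3. Q.E.D.

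{\bf Proof of Corollary 1:} All points are deep. Over a compact subinterval of $I$ the leaves have bounded $\ell$-diameter, so $f-\ell$ is bounded. Hence $F$ is proper. On each level the restriction of $f$ to $\{\theta_1=\theta_2=0\}$ is at bounded distance from the identity of $\R^2$, so it is onto. Q.E.D.

\subsection{Examples}
1) {\bf The negative vertex}: Let $P=1+z_1+z_2$, and let ${\cal A}=\ell(Z)$ be its amoeba. Normalize $d^c$ by $d^c\ell_j=d\theta_j$. For $t>0$ put
\[\omega^t=\varpi_\flat+t\,dd^c\psi,\qquad \psi=\log\Big(\sqrt{1+|z_1|^2+|z_2|^2}+|x|^2+|y|^2\Big).\]
The function $\psi$ is plurisubharmonic, and strictly so in $(x,y)$. Thus $\omega^t$ is K\"ahler. Its moment map is $2t(|x|^2-|y|^2)e^{-\psi}$, and $I=(-2t,2t)$.

\begin{thm}
Each $(X,\omega^t,\Omega)$ has a proper SLag torus fibration over $I\times\R^2$. Let $\{0\}\times\Delta_t$ be its discriminant. If $E\subset\mathrm{int}\,{\cal A}$ and $E'\subset\R^2-{\cal A}$ are compact, then $E\subset\Delta_t$ and $E'\cap\Delta_t=\emptyset$ for small $t$. In particular the discriminant then has codimension one.
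\end{thm}
{\bf Proof:} Given $\ell^0\in\R^2$, write $(1,e^{\ell^0_1},e^{\ell^0_2})=Ra$ with $|a|=1$. Rescale $z_j$ by $e^{\ell^0_j}$, and $x,y$ by $\sqrt R$. This preserves $\Omega$ and $\varpi_\flat$. The equation of $X$ becomes $xy=a_0+a_1z_1+a_2z_2$. Up to a constant $\psi$ keeps its form, with $a_0^2+a_1^2|z_1|^2+a_2^2|z_2|^2$ under the root. These data are smooth for every unit vector $a$, including those with zero entries. By compactness of the sphere $\omega^t$ has bounded geometry, and Corollary 1 applies.

Let $0<\nu\le1$. The level $\{\mu=t\nu\}$ does not depend on $t$. Its reduced form is $\varpi_\flat+t\,d\kappa_\nu$, where $\kappa_\nu$ is induced by $d^c\psi-\nu\,d\arg x$, and $d\kappa_\nu\ge0$. By the same compactness $d\kappa_\nu$ is bounded for each $\nu$, and $\kappa_\nu$ is bounded uniformly in $\nu$ in the metric of $\varpi_\flat+d\kappa_\nu$. So $|\kappa_\nu|\le Ct^{-1/2}$ in the metric of $\varpi_\flat+t\,d\kappa_\nu$, for $t\le1$. Let $\Sigma_{t,\nu,b}$ be the leaf with barycenter $b$. Integrating (\ref{speed}) and (\ref{kappa}) from $t=0$, we get
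\[\Big|\int_{\Sigma_{t,\nu,b}}\chi\alpha-\int_{\ell^{-1}(b)}\chi\alpha\Big|\le C\sqrt t\,\sup|d\chi|_{g_\flat}.\]
Let $t,\nu\to0$ and $b\to b_0$. On compact subsets of $Y-Z$ the reduced forms converge smoothly to $\varpi_\flat$. The leaves are calibrated by $\alpha$. So by Allard's theorem \cite{Si} they converge there smoothly, with multiplicity one, to $\ell^{-1}(b_0)$.

If $b_0\in E'$, the leaves are connected and so converge to $\ell^{-1}(b_0)$ as a whole. Thus $|P|$ is bounded below on them. If $b_0\in E$, then $P$ has a non-degenerate zero on $\ell^{-1}(b_0)$. A small circle about it is approximated by loops in the leaves, along which $P$ has winding number $\pm1$. These loops are contractible in $Y$, hence in the leaves. So $P$ vanishes somewhere on each leaf. By compactness of $E$ and $E'$, both conclusions hold uniformly for small $t$ and $\nu$. Now fix $t$ and let $\nu\to0$. By (\ref{comp}), $L_{0,b}$ meets $Z$ for $b\in E$ and misses $Z$ for $b\in E'$. Q.E.D.

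2) {\bf Ricci-flat metrics}: Li \cite[Theorem 1.4 and Chapter 4]{Li} constructs invariant Ricci-flat metrics on open subsets of the negative vertex. They depend on a Hermitian $2\times2$ matrix. Fix this matrix up to scale, and let its determinant $A$ tend to infinity. We take three properties from his construction. The domain contains a set $M$ as in Section 2.1, with $B$ and $I$ of radius $\exp(A^c)$. Near each point the metric is close in H\"older norm to a flat circle bundle or to the product of Taub-NUT space with $\C$, and the length scales of these models lie between fixed powers of $A$. Finally $\omega$ is exact when the homological constraint of \cite[Section 4.12]{Li} holds. This constraint is necessary for the SLag tori to exist, and we assume it.

By elliptic regularity for Ricci-flat metrics, all points over $\frac34B\times\frac34I$ are $\delta$-regular with $\delta$ a fixed negative power of $A$. So for large $A$ every point over $\frac12B\times\frac12I$ is deep. By Theorem 1 this region has a SLag fibration for the Ricci-flat metric, whose fibers are cut out by compact SLag cycles in $M$.

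{\bf Remark 1}: We do not classify the singularities of the fibers that meet $Z$, and we prove that the discriminant has codimension one only in Theorem 3. The metrics in \cite{AAK} come from toric compactifications and do not have bounded geometry, so Corollary 1 does not cover those particular metrics.

\section{Jacobi fields near the fixed curve}
In this section we fix a leaf $\Sigma$ of $\omega_\lambda$ and a Jacobi field with $|db(V)|=1$. Its pair $\Phi$ is injective on $\tilde\Sigma$, and we must bound $|V|=|\nabla\phi|$ from below. The letter $K$ denotes any quantity of the form $\exp(C\sqrt\Lambda)$. It is smaller than every negative power of $|\lambda|$ as $\lambda\to0$.

\subsection{Distortion of injective pairs}
Put $\|(a_1,a_2)\|_s=|a_1|+|a_2|/s$, and let $\diam_s$ denote diameter in this norm.

\begin{lem}
Let $U\subset U'$ be $s$-patches, such that every path from $U$ to $\partial U'$ has length at least $\delta s$. Let $\Psi=(h,h^*)$ be an injective pair on a simply connected domain containing $U'$. If $q_1,q_2\in U$ and $d(q_1,q_2)\ge\delta s$, then
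\[\diam_s\Psi(U)\le K\|\Psi(q_1)-\Psi(q_2)\|_s .\]
The constant in $K$ depends on $\delta$.
\end{lem}
{\bf Proof:} Assume $\Psi(q_1)=0$. Put $k=\sqrt\Lambda/s$ and $R=|h+ikh^*|$. Let $t_1=R(q_2)$, and let $t_1<t_2<\sup_UR$. (If there is no such $t_2$, we are done.) For $t_1<t<t_2$ some component $\Gamma$ of $\{R=t\}\cap U'$ meets $U$. We claim that $\length(\Gamma)\ge cs$.

If $\Gamma$ is not compact, it approaches $\partial U'$ and the claim is clear. Otherwise $\Gamma$ bounds a disc $G$, which $h+ikh^*$ maps onto the disc of radius $t$. By injectivity $G$ contains $q_1$ and $q_2$. If $\length(\Gamma)<\delta s/4$, then one of the $q_j$ is at distance at least $\delta s/4$ from $\Gamma$. So $\vol(G)\ge cs^3$ by Lemma 2(a), and Lemma 2(c) gives the claim.

Let $T=\log(t_2/t_1)$. The Jacobian of $h+ikh^*$ is $k\sigma|\nabla h|^2$, and $|\nabla R|^2\le(1+k^2\sigma^2)|\nabla h|^2$. We integrate over $U'\cap\{t_1<R<t_2\}$. The coarea formula gives
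\[csT\le\int\frac{|\nabla R|}R\,dA\le\Big(\int\frac{k\sigma|\nabla h|^2}{R^2}\,dA\Big)^{1/2}\Big(\int\Big(k\sigma+\frac1{k\sigma}\Big)dA\Big)^{1/2}.\]
The first integral on the right is at most $2\pi T$, by injectivity. The second is at most $C\sqrt\Lambda s^2$, by Lemma 2(b). Hence $T\le C\sqrt\Lambda$. Passing to the norm $\|\cdot\|_s$ costs only a factor $C\sqrt\Lambda$. Q.E.D.

\subsection{Comparison with harmonic functions}
Fix $p\in Z$, and choose holomorphic coordinates $(\zeta,P)$ on $Y$ centered at $p$. Multiply $x,y,\zeta$ by constants so that $g$ is Euclidean at $p$, and put $\varrho^2=|x|^2+|y|^2+|\zeta|^2$. For a unit complex number $e$ write $e\zeta=u_1+iu_2$. Let $\Omega_Y=e'\,d(e\zeta)\wedge dP$ at $p$, and write $e'P=v_1-iv_2$. Near $p$ we have on $\Sigma$
\begin{equation}\label{loc}
\begin{gathered}
\cL\varrho^2\ge1,\qquad |\cL u_j|\le C,\qquad |\nabla u_1|^2+|\nabla u_2|^2=1+O(\varrho),\\
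|dv_j-\sigma*du_j|\le C\varrho\sigma .
\end{gathered}
\end{equation}
The first line holds because the lift is minimal and Lagrangian. The second is (\ref{star}) for $V=\partial/\partial u_2$ and $V=\partial/\partial u_1$.

Fix $q\in\tilde\Sigma$ close to $p$, and put $\varrho_0=\varrho(q)$. Then $|\lambda|\le C\varrho_0^2$. For small $s\ge4\varrho_0$ let $D_s$ be the component of $\{\varrho<s\}$ through $q$. It is a $Cs$-patch.

Each $D_s$ is simply connected. Indeed Lemma 2(b) gives a regular value $t\in(s,2s)$ with $\length(\partial D_t)\le Cs$. By Lemma 2(c), the disc bounded by the outer boundary curve of $D_t$ has volume at most $Cs^3$. By Lemma 2(a) this disc stays within distance $Cs$ of $p$. On it the maximum principle for $\varrho^2$ shows that $D_s$ has no holes.

For a pair $\Psi$ put $N_\Psi(s)=\diam_s\Psi(D_s)$. Write $N=N_\Phi$ and $n(s)=N(s)/s$. Suppose that $\Psi$ is injective on $D_{2s}$, and that $q_1,q_2\in\overline{D_s}$ satisfy $|\varrho(q_1)-\varrho(q_2)|\ge s/4$. Lemma 4 gives
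\begin{equation}\label{two}
N_\Psi(s)\le K\|\Psi(q_1)-\Psi(q_2)\|_s .
\end{equation}
Applying this at scale $2s$ to $q$ and a point of $\partial D_s$, we get
\begin{equation}\label{double}
N(2s)\le KN(s).
\end{equation}
We cannot afford to use (\ref{double}) at every dyadic scale. The next lemma crosses many scales for the same price.

\begin{lem}
Let $2s\le S$. Let $\cH$ be a $2$-dimensional space of bounded harmonic functions on $D_{8S}$, such that $\osc_{D_s}h\ge m\osc_{D_{8S}}h>0$ for all non-zero $h\in\cH$. Then $N(s)\ge K^{-1}mN(S)$.
\end{lem}
{\bf Proof:} Write $[h]=\osc_{D_{8S}}h$. Let $H$ be the pair of $h$, shifted so that $H(q)=0$. The Caccioppoli inequality gives $\int_{D_{4S}}|\nabla h|^2\alpha\le CS[h]^2$. Hence
\[\int_{D_{4S}}|\nabla h^*|\,dA=\int_{D_{4S}}|\nabla h|\,\alpha\le CS^2[h].\]
So for some regular $t\in(2S,4S)$ the oscillation of $h^*$ on the Jordan curve $\partial D_t$ is at most $CS[h]$. By the maximum principle $N_H(2S)\le C[h]$.

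By (\ref{two}), the sets $\Phi(D_S)$ and $\Phi(\partial D_{2S})$ are at $\|\cdot\|_S$-distance at least $K^{-1}N(S)$. Enlarge $K$, and put $a=K^{-1}N(S)$. If $[h]\le a$, the homotopy $\Phi+tH$ shows that $\Phi+H$ has degree one on $D_{2S}$ over each of its values on $D_S$. All local degrees are positive. So $\Phi+H$ is injective on $D_S$.

Fix $q'\in\partial D_s$, and let $w=\Phi(q')-\Phi(q)$. By injectivity, the linear map $h\mapsto H(q')$ from $\cH$ to $\R^2$ omits the value $-w$ on $\{[h]\le a\}$. Hence there is $h$ with $[h]=a$ and $\|H(q')\|_s\le\|w\|_s$. Indeed we take $h$ in the kernel if the map is singular, and otherwise we scale down the preimage of $-w$. For this $h$, (\ref{two}) gives $N_{\Phi+H}(s)\le2K\|w\|_s\le2KN(s)$. Therefore
\[ma\le\osc_{D_s}h\le N_{\Phi+H}(s)+N(s)\le3KN(s).\]
Q.E.D.

\subsection{Thin scales}
The natural choice of $\cH$ is a space close to the span of $u_1$ and $u_2$. It fails when $\zeta(D_s)$ is close to a line, for instance when the lift resembles two $3$-planes meeting along a line in $Z$. We then replace $u_2$ by a harmonic function that jumps across the neck between the planes.

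\begin{lem}
There is $\tau_0>0$ with the following property. Suppose that
\[\max\big(S,(\varrho_0/S)^8\big)\le\tau\le\tau_0,\]
and that $\osc_{D_S}u_2\le\tau S$ for some $e$. Then $n(s)\ge K^{-1}n(S)$ for $\tau^{1/100}S\le s\le S$. If moreover $s\le S/64$, then $v_1$ takes both values $\pm cs^2$ on $D_s$.
\end{lem}
{\bf Proof:} By (\ref{double}) we may assume $s\le S/64$.

We first show that $v_2$ is small. Since $|\cL u_2|\le C$ and $S\le\tau$, the Caccioppoli inequality and (\ref{loc}) give
\begin{equation}\label{energy}
\int_{D_{S/2}}|\nabla u_2|^2\alpha\le C\tau^2S^3,\qquad\int_{D_{S/2}}|\nabla v_2|\,dA\le C\tau S^3 .
\end{equation}
Choose a regular $t\in(S/4,S/2)$ with $\osc_{\partial D_t}v_2\le C\tau S^2$. Let $v^+=\max_{\partial D_t}v_2$, and write $\sup_{D_t}v_2=v^++kS^2$. Apply Lemma 2(c) to the superlevel sets of $v_2$ above $v^+$. The coarea formula gives
\[\int_{D_t}(v_2-v^+)_+\,\alpha\le CS^2\int_{D_t}|\nabla v_2|\,dA\le C\tau S^5 .\]
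The function $v_2$ is $CS$-Lipschitz for $d$. So $v_2\ge v^++kS^2/2$ on $U(q',ckS)\subset D_t$, where $q'$ is a maximum point. By Lemma 2(a) the left side is at least $ck^4S^5$. Thus $k\le C\tau^{1/4}$. The same argument applies to $-v_2$. Since $\varrho_0\le\tau^{1/8}S$, we conclude that on $D=D_{S/4}$
\[u_2^2+|v_2|+|\lambda|\le C\tau^{1/4}S^2 .\]
By (\ref{comp}) it follows that on $D$
\begin{equation}\label{neck}
r^2\le C|v_1|+r_*^2,\qquad\mbox{where } r_*=C\tau^{1/8}S .
\end{equation}
Note that $r_*/s$ is small when $\tau_0$ is small.

Next we find points on both sides of the neck. On $\partial D_s$ we have $s^2\le u_1^2+C|v_1|+Cr_*^2$. So the map $(u_1,v_1):D_s\to\R^2$ has a well-defined degree over the region $O=\{u_1^2+|v_1|<2cs^2\}$, for small $c$. The preimage $G$ of $O$ contains $U(q,c's)$ for a constant $c'>0$. By (\ref{loc}) and (\ref{energy}),
\[\int_Gdu_1\wedge dv_1\ge\int_G\Big(\frac12-|\nabla u_2|^2\Big)\alpha\ge c''s^3-C\tau^2S^3>0 .\]
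So the degree is non-zero, and the map covers $O$. In particular $\osc_{D_s}u_1\ge cs$, and there are $q_\pm\in D_s$ with $u_1(q_\pm)=0$ and $v_1(q_\pm)=\pm cs^2$.

By (\ref{neck}), $v_1\ne0$ wherever $r>r_*$. Let $h_2$ be a harmonic function on $D$ whose boundary values are continuous, lie in $[-1,1]$, and equal the sign of $v_1$ where $r\ge2r_*$. Put $w(r)=\log r+Cr$, as in Lemma 2(d). On $D\cap\{v_1>0,\ r>2r_*\}$ the maximum principle gives
\[h_2\ge-1+2\,\frac{w(r)-w(2r_*)}{w(S)-w(2r_*)} .\]
At $q_+$ we have $r\ge c\tau^{1/100}S$. So the fraction there is at least $1-8/100-o(1)$ as $\tau\to0$, and $h_2(q_+)\ge1/2$. Likewise $h_2(q_-)\le-1/2$.

Let $h_1$ be the harmonic function on $D$ with the boundary values of $u_1$. Using $\varrho^2$ as a barrier, we get $|h_1-u_1|\le CS^2$. For $h=a_1h_1/S+a_2h_2$ we have $\osc_Dh\le C(|a_1|+|a_2|)$. Since $S\le\tau$ is much smaller than $s/S$, we also have
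\[\osc_{D_s}h\ge|a_2|-CS|a_1|,\qquad\osc_{D_s}h\ge c|a_1|s/S-2|a_2| .\]
Adding three times the first inequality to the second gives $\osc_{D_s}h\ge c(s/S)(|a_1|+|a_2|)$. Lemma 5, applied with $S/32$ in place of $S$, and (\ref{double}) finish the proof. Q.E.D.

{\bf Proof of Theorem 1(iii):} Suppose that $L_{0,b}$ is a $C^1$ submanifold near $p\in Z$. Its tangent space at $p$ is invariant and $3$-dimensional. So it is the sum of a real line in $T_pZ$ and a plane swept out by the multiples of one orbit. On this plane $xy$ takes values in a ray. Hence for a suitable $e$ we have $u_2=o(\varrho)$ on $L_{0,b}$, and $v_1$ has one sign up to $o(\varrho^2)$. Fix a small $S$. For large $k$, Lemma 6 applies to the leaves $\Sigma_{\lambda_k}$, with base points tending to $p$, $\tau=\tau_0$ and $s=S/64$. In the limit $v_1$ takes both values $\pm cs^2$ on $L_{0,b}\cap\{\varrho\le s\}$. This is a contradiction. Q.E.D.

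\subsection{Proof of Theorem 2}
We may assume $\varepsilon<1/4$. Constants may now depend on $\varepsilon$. We bound the oscillation of $\Phi$ near a point $q$ at a fixed scale, then at the scale $r(q)$, and finally we pass to the gradient.

{\bf Step 1: a fixed scale.} Fix a small $s$, and put $N_q=\diam_1\Phi(U(q,s))$. This is invariant under deck transformations. If $U(q,s)$ meets $U(q',s)$, then $N_{q'}\le KN_q$. To see this, apply Lemma 4 to $U(q,3s)\subset U(q,4s)$ and to two points of $U(q,s)$ at distance $s/2$.

Choose a maximal disjoint family of sets $U(q_i,s/2)$ in $\Sigma$. By Lemma 2(a) their number is bounded, and the sets $U(q_i,s)$ cover $\Sigma$. So all the $N_q$ agree up to a factor $K$. Each $U(q_i,s)$ lies in a small ball of $Y$. Hence $\pi_1(\Sigma)=\mathbb{Z}^2$ is generated by loops of bounded class, each of which runs through a bounded chain of these sets. Since $|db(V)|=1$, the period of $\phi^*$ on one of these loops is at least $c$ in absolute value. Therefore $N_q\ge K^{-1}$ for all $q$.

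{\bf Step 2: descent.} Fix a small $S_1$ and a large $A$, with $S_1^\varepsilon\le\tau_0$ and $A^{-8}\le\tau_0$. Let $q$ be close to $Z$, and let $p$ be the nearest point of $Z$, so that $\varrho_0\asymp r(q)$. Assume $A\varrho_0\le S_1$. Step 1 gives $n(S_1)\ge K^{-1}$. Call a scale $T$ {\it thin} if $\osc_{D_T}u_2\le T^{1+\varepsilon}$ for some $e$. We claim that
\begin{equation}\label{descent}
n(s)\ge K^{-C\log\Lambda}s^\varepsilon n(S)\qquad\mbox{for } A\varrho_0\le s\le S\le\min(s^{2/3},S_1).
\end{equation}

Among the scales $2^js\le S$, $j\ge0$, let $s'$ be the smallest that is not thin. If all of them are thin, let $s'$ be the largest. We first show that $n(s')\ge K^{-1}s^\varepsilon n(S)$. If $2s'>S$, this follows from (\ref{double}). Otherwise $s'$ is not thin. Let $\cH$ be spanned by the harmonic functions on $D_{8S}$ with the boundary values of $u_1$ and $u_2$. They differ from $u_1$ and $u_2$ by at most $CS^2\le Cs^{4/3}$, which is much smaller than $(s')^{1+\varepsilon}$. So Lemma 5 applies with $m=c(s')^{1+\varepsilon}/S$, and gives the stated bound.

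If $s'>s$, we use (\ref{double}) once. All remaining scales $2^js$ are thin. We descend through them by Lemma 6, taking $\tau=\max(T^\varepsilon,(\varrho_0/T)^8)$ at the current scale $T$. Each step except the last leads to a dyadic scale below $\tau^{1/200}T$. So it either multiplies $\log(1/T)$ by at least $1+\varepsilon/200$, or multiplies $\log(T/\varrho_0)$ by at most $24/25$. Both logarithms vary monotonically and lie between $1$ and $C\Lambda$. Hence there are at most $C\log\Lambda$ steps, and (\ref{descent}) follows.

Apply (\ref{descent}) with $s=A\varrho_0$, $(A\varrho_0)^{2/3}$, $(A\varrho_0)^{4/9},\ldots$, until $S_1$ is reached. This takes at most $C\log\Lambda$ applications. Since $\varrho_0^2\ge c|\lambda|$, we obtain
\[n(A\varrho_0)\ge\exp\big(-C\sqrt\Lambda\log^2\Lambda\big)\,\varrho_0^{3\varepsilon}\ge c|\lambda|^{2\varepsilon}.\]

For the remaining points $q$ the number $r(q)$ is bounded below, and we use Step 1 directly. In both cases, with $\rho=r(q)$, we have found a $C\rho$-patch $U\supset U(q,c\rho)$ to which Lemma 4 applies, and
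\begin{equation}\label{last}
\diam_\rho\Phi(U)\ge c|\lambda|^{2\varepsilon}\rho .
\end{equation}

{\bf Step 3: the gradient.} The orbit of $q$ has length comparable to $\rho$. So after rescaling by $\rho^{-1}$, the data $g_\lambda$, $J$ and $\sigma/\sigma(q)$ have uniformly bounded geometry on a ball of fixed radius about $q$. Let $d_q$ be the $g_\lambda$-distance from $q$. By monotonicity for $J$-holomorphic curves and Lemma 2(b), the area of $\Sigma\cap\{d_q<t\}$ is at most $Ct^2$ for $t\le c\rho$. Let $U_0\subset U$ be the component of $\{d_q<c_1\rho\}$ through $q$, with $c_1$ small. Then $d_q^2$ is $\cL$-subharmonic near $U_0$, and $U_0$ is a disc by the argument given for $D_s$.

Let $j$ be a conformal map of the unit disc onto $U_0$ with $j(0)=q$, and let $\mathbb{D}'$ be the disc of radius $1/2$. The map $j$ is $J$-holomorphic and has small image. By Gromov's Schwarz lemma \cite{Gro}, its rescaled derivatives are bounded on compact sets. In particular $|dj(0)|\le C\rho$.

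Let $t=\sup_{\mathbb{D}'}d_q\circ j$ and $T=\log(c_1\rho/t)$. By the area bound, $\log\max(d_q,t)$ has Dirichlet energy at most $C(1+T)$ on $U_0$. It increases by $T$ across the annulus between $\mathbb{D}'$ and the unit circle, so its energy is at least $cT^2$. Hence $t\ge c\rho$. Put $\Psi=(\phi,\phi^*/\sigma(q))\circ j$. Lemma 4 and (\ref{last}) give
\[\diam\Psi(\mathbb{D}')\ge K^{-1}|\lambda|^{2\varepsilon}\rho .\]

The map $\Psi$ is an injective pair on the unit disc for the weight $(\sigma\circ j)/\sigma(q)$. This weight lies in $[1/2,2]$, and its derivatives are bounded on compact sets. Normalize such maps by $\Psi(0)=0$ and $\diam\Psi(\mathbb{D}')=1$. They are then $2$-quasiconformal embeddings, and form a normal family with injective limits \cite{AIM}. By the Schauder estimates the convergence is in $C^1$ on compact sets. The limits are injective pairs, so their differentials do not vanish. It follows that $|d\Psi(0)|\ge c\diam\Psi(\mathbb{D}')$.

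Finally $|d\Psi(0)|\le C\rho|\nabla\phi(q)|$. Therefore
\[|V(q)|=|\nabla\phi(q)|\ge K^{-1}|\lambda|^{2\varepsilon}\ge c|\lambda|^{3\varepsilon}.\]
Since $\varepsilon$ was arbitrary, Theorem 2 follows. Q.E.D.

\end{document}
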